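\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exend}{\hfill$\Diamond$}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Localisation for weak model sets]
{Anderson localisation for weak model sets\\ of extremal density}
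\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weak model sets of extremal density, such as the square-free integers,
have pure point diffraction and dynamical spectra, as regular model
sets do. We show that their electronic spectra can nevertheless be
those of a random medium. When the potential of a Schr\"odinger
operator is any non-zero multiple of the indicator function of the
$k$-free integers, the Lyapunov exponent is positive at every energy.
Almost every element of the hull has pure point spectrum, with
exponentially decaying eigenfunctions and dynamical localisation. For
the $k$-free integers themselves, the spectral measures live on a set
of capacity zero. Localisation extends to coprime sieves with
polynomial tails, and to suitable compact windows for every irrational
rotation. It follows from a general criterion that needs only
$L^{\alpha}$ conditionally independent sites in an interval of length
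$L$, and is thus compatible with zero entropy.
\end{abstract}

\maketitle

\section{Introduction}

There are two standard ways to probe a point set with waves. Its
diffraction measure records how it scatters radiation, while a
Schr\"odinger operator with a potential on its points describes how an
electron moves through it. For Sturmian chains, the simplest aperiodic
model sets, the diffraction is pure point and the operator has purely
singular continuous spectrum \cite{BIST,DKL}. For independently
occupied sites, the diffraction has a diffuse background and the
operator has a basis of exponentially decaying eigenfunctions
\cite{CKM}, which is known as Anderson localisation. How the two kinds
of spectra are related is a basic question of aperiodic order; see
\cite{BDG} for an overview and \cite{Adi} for open problems.

Weak model sets are a natural test case. Baake, Huck and Strungaru
\cite{BHS} proved that extremal density makes them pure point
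diffractive, and that their patch frequency measure has pure point
dynamical spectrum, hence zero entropy. This explains the behaviour of
the square-free integers and of many related sieves \cite{BMP,CS,ELD};
see \cite{Ara} for recent extensions. Much less is known about their
operators. Kotani's theorem \cite{Kot} gives a positive Lyapunov
exponent at Lebesgue-almost every energy, and Bourgain \cite{Bou}
obtained such a statement for the M\"obius function, in answer to a
question of Sarnak. These results exclude absolutely continuous
spectrum. They apply equally to Sturmian chains, and so cannot decide
between singular continuous and point spectrum.

In this paper, we determine the spectral type for the $k$-free
integers, and for all coprime sieves with polynomial tails that leave
some neighbouring sites occupied. At every non-zero coupling, almost
every element of the hull is Anderson localised throughout its
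spectrum, and wave packets do not spread (Theorem~\ref{thm:sieve} and
Corollary~\ref{coro:kfree}). The same happens for suitable compact
windows in the cut and project scheme of any irrational rotation
(Theorem~\ref{thm:circle}). The analogy between weak and regular model
sets, which is complete for the two spectra considered in \cite{BHS},
thus breaks down for the third one.

Localisation is well known for some almost periodic potentials that
take infinitely many values \cite{Jit,DG}. We know of no published
localisation result for the two-valued potential of a pure point
diffractive point set. There is no continuous parameter here that
separates the site energies, and distant parts of the set are far from
independent. Our substitute is a property that we call \emph{thin
disorder}: at each length scale, a vanishing proportion of the sites is
conditionally independent. We show that this alone forces a positive
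Lyapunov exponent (Theorem~\ref{thm:positive}) and localisation
(Theorem~\ref{thm:loc}).

Several ideas are borrowed. The $L^2$-contraction in
Section~\ref{sec:lyap} is Furstenberg's \cite{Fur}, and was applied to
non-stationary products in \cite{SVW,Gol}. Free sites go back to
Bourgain and Kenig \cite{BK}, and our doubling inequality is in the
spirit of the avalanche principle \cite{GS}. Close eigenvalues are
traced to disjoint intervals as in \cite{Klo}, and the final step
follows the pattern of \cite{JZ}. Two further ingredients make up for
the missing independence. One is a bound on angles relative to the
actual norm of a transfer matrix. The other is a count of resonances
that is uniform in the energy and needs only the ergodic theorem.

\section{Preliminaries and background}\label{sec:prelim}

All our cut and project schemes have direct space $\ZZ$. Let $H$ be a
compact metrisable Abelian group with normalised Haar measure $\theta$,
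and let $e\in H$ generate a dense subgroup. With the lattice
$\{(n,ne)\mid n\in\ZZ\}$, a compact window $W\subseteq H$ of positive
measure defines the weak model sets with indicator functions
\begin{equation}\label{eq:wms}
   \eta_h(n)\,=\,1_W(h+ne)\,,\qquad h\in H .
\end{equation}
Such a set has \emph{maximal density} if its density along $[-N,N]$ is
$\theta(W)$. By the ergodic theorem, this holds for almost every $h$.
When $h$ is distributed according to $\theta$, the process $\eta_h$ is
stationary and ergodic. Its law is the patch frequency measure of each
set of maximal density in the family, and the diffraction measure is
$\sum_{\chi\in\widehat H}|\widehat{1_W}(\chi)|^2\,\delta_{\chi(e)}$;
see \cite{BHS}.

More generally, let $\eta$ be any stationary ergodic process with
values in $\{0,1\}$. We fix a real number $\lambda\ne0$ and consider
the operator
\[
   (J\psi)(n)\,=\,\psi(n+1)+\psi(n-1)+\lambda\,\eta(n)\,\psi(n)
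\]
on $\ell^2(\ZZ)$. For a finite interval $I\subset\ZZ$ with $|I|$ sites,
let $J_I$ be its restriction to $I$, and put $P_I(z)=\det(z-J_I)$, with
$P_\varnothing=1$. All spectra lie in $[-2-|\lambda|,2+|\lambda|]$, and
we use energies $E$ from $\cE=[-3-|\lambda|,3+|\lambda|]$. The letters
$c$ and $C$ denote positive constants that do not depend on the energy
or on the length scale.

The transfer matrix $M_{[a,b]}=T(b)\cdots T(a)$, where
\[
   T(n)\,=\,\begin{pmatrix}E-\lambda\eta(n)&-1\\1&0\end{pmatrix},
\]
maps $(\psi(a),\psi(a-1))$ to $(\psi(b+1),\psi(b))$ when $J\psi=E\psi$.
For $E\in\cE$, one has $1\leqslant\|M_I\|=\|M_I^{-1}\|\leqslant
\ee^{\kappa|I|}$ with $\kappa=\log(4+2|\lambda|)$. The \emph{Lyapunov
exponent} $\gamma$ and the \emph{density of states} $\nu$ are defined
by
\[
   \gamma(E)=\lim_{L\to\infty}\frac1L\,\EE\log\|M_{[1,L]}\|
   \qquad\text{and}\qquad
   \int\varphi\dd\nu=\EE\,\langle\delta_0,\varphi(J)\delta_0\rangle .
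\]
The following results are standard; see \cite{CrS} for the first and
\cite{DF} for general background.

\begin{fact}\label{fact:standard}
\textup{(1)} For all $E\in\RR$, one has the Thouless formula
$\gamma(E)=\int\log|E-x|\dd\nu(x)$.

\textup{(2)} The spectral measures of $J$ are concentrated on the set
of those $E\in\cE$ for which $J\psi=E\psi$ has a non-zero, polynomially
bounded solution.

\textup{(3)} If $J\psi=E\psi$ and $x\in I=[a,b]$, Cramer's rule gives
\[
   |P_I(E)|\,|\psi(x)|\,\leqslant\,
   |P_{[x+1,b]}(E)|\,|\psi(a-1)|+|P_{[a,x-1]}(E)|\,|\psi(b+1)| .
\]

\textup{(4)} Let $n(I,\Delta)$ be the number of eigenvalues of $J_I$ in
a real interval $\Delta$. By interlacing, adding a site at one end of
$I$ changes this number by at most $1$. If $I$ is cut into two
intervals $I_1$ and $I_2$, then
$|n(I,\Delta)-n(I_1,\Delta)-n(I_2,\Delta)|\leqslant2$. \qed
\end{fact}

We call a sequence \emph{generic} if every finite word occurs in it,
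both along $[1,N]$ and along $[-N,-1]$, with the frequency prescribed
by the process. Almost every realisation is generic.

\begin{fact}\label{fact:trace}
For a generic sequence, one has
$\tr\varphi(J_I)=|I|\int\varphi\dd\nu+o(N)$ as $N\to\infty$, uniformly
over intervals $I\subseteq[-N,N]$ and over $\varphi$ in any compact
subset of $C(\cE)$.
\end{fact}

\begin{proof}
For a polynomial $\varphi$, the trace differs by $O(1)$ from
$\sum_{n\in I}\langle\delta_n,\varphi(J)\delta_n\rangle$, where each
term depends on boundedly many letters near $n$. This sum is a sum or a
difference of two sums that start at the origin, and each of those
equals its expectation up to $o(N)$. The general case follows by
uniform approximation with finitely many polynomials.
\end{proof}

\section{Square-free integers as guiding example}\label{sec:example}

The square-free integers arise from
$H=\prod_p\ZZ/p^2\ZZ$, with $e=(1,1,\ldots)$ and the window
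$W=\prod_p(\ZZ/p^2\ZZ\setminus\{0\})$. A random element $\eta_h$ of the
hull is obtained by deleting from $\ZZ$ one residue class modulo $p^2$
for each prime $p$, where the classes are independent and uniformly
distributed. The Bragg peaks sit at the rationals with cube-free
denominator, and there is no diffuse scattering \cite{BMP}.

Now look at an interval of length $L$. The small primes produce a
pattern over which we have little control. A prime with $p^2>2L$,
however, deletes at most one site, at a uniformly distributed position.
The expected number of these deletions is of order $\sqrt{L}/\log L$,
and they act as sparse random impurities in the pattern of the small
primes. This disorder is tied to the scale $L$. On much longer
intervals, the primes responsible for most of it repeat periodically,
and larger primes take over their role.

It is convenient to let each impurity choose between two neighbouring
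sites and being absent. This leads to the following concepts.

\begin{definition}
A \emph{template} on an interval $I$ is a probability measure on
$\{0,1\}^I$ of the following form. Some disjoint pairs
$\{n,n+1\}\subseteq I$, the \emph{free pairs}, independently carry one
of the words $11$, $01$ and $10$, each with probability $\frac13$. All
other letters are deterministic.
\end{definition}

\begin{definition}\label{def:thin}
Let $\alpha,\beta\in(0,1)$ and put $t_L=\lceil L^{\beta}\rceil$. A
template on $[1,L]$ is \emph{rich} if every subinterval of length $t_L$
contains at least $L^{\alpha}$ free pairs. A stationary process has
\emph{thin disorder} if there are $\alpha$ and $\beta$ such that, for
all large $L$, the law of $\eta|_{[1,L]}$ is within total variation
distance $\ee^{-L^{\alpha}}$ of a mixture of rich templates.
\end{definition}

Nothing is assumed about the deterministic letters, or about the
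relation between different values of $L$. We shall verify thin disorder
for the square-free integers in Section~\ref{sec:appl}. In the next two
sections, $\eta$ is an arbitrary stationary ergodic process with thin
disorder.

\section{Transfer matrices and Lyapunov exponent}\label{sec:lyap}

Let $T$ be the transfer matrix of an occupied site, and put
\[
   U=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad
   U'=\begin{pmatrix}1&0\\-\lambda&1\end{pmatrix}.
\]
The transfer matrix of an empty site is $UT=TU'$. Consequently, that of
a free pair is $TBT$, where $B$ is uniformly distributed on
$\{1,U,U'\}$. Note that $B$ does not depend on the energy. Let $\pi$ be
the unitary representation $\pi(g)f=f\circ g^{-1}$ of
$\mathrm{SL}(2,\RR)$ on $L^2(\RR^2)$.

\begin{fact}\label{fact:gap}
The operator $\frac13\bigl(1+\pi(U)+\pi(U')\bigr)$ has norm $\rho<1$.
\end{fact}

\begin{proof}
Otherwise, there are unit vectors $f_i$ such that both $\pi(U)f_i-f_i$
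and $\pi(U')f_i-f_i$ tend to $0$. Project the probability measures
$|f_i|^2\dd x$ to the projective line. Any weak accumulation point is
invariant under $U$ and $U'$. But the only invariant probability
measure of either matrix is the point mass at its fixed point, and the
two fixed points differ.
\end{proof}

For vectors in $\RR^2$, we write $v\wedge w=\det(v,w)$.

\begin{lemma}\label{lem:matrix}
Let $\eta$ be distributed according to a template, let $Q$ be an
interval of length $t$ that contains at least $m$ free pairs, and let
$E\in\cE$. Conditionally on the letters outside $Q$, one has
\[
   \PP\bigl(\|M_Q\|\leqslant R\bigr)\,\leqslant\,R\rho^m
   \qquad\text{and}\qquad
   \PP\bigl(|M_Qv\wedge w|\leqslant\|M_Q\|^{-3}\bigr)
   \,\leqslant\,Ct^2\rho^m
\]
for all $R>0$ and all unit vectors $v,w$ that depend only on those
letters.
\end{lemma}

\begin{proof}
Condition on everything except $m$ free pairs inside $Q$. Then
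$M=M_Q$ has the form $A_mB_mA_{m-1}\cdots B_1A_0$, with fixed
$A_i\in\mathrm{SL}(2,\RR)$ and independent copies $B_i$ of $B$. Since
the $\pi(A_i)$ are unitary, $\|\EE\,\pi(M)\|\leqslant\rho^m$. For sets
$X,Y\subset\RR^2$ of finite positive area, we pair $\EE\,\pi(M)1_X$
with $1_Y$ and obtain
\begin{equation}\label{eq:incl}
   \PP(MX\subseteq Y)\,\leqslant\,\rho^m\sqrt{|Y|/|X|}\,.
\end{equation}
Centred discs of radii $1$ and $R$ give the first claim.

For the second, fix integer powers $r,s$ of $2$ and consider the event
that
\[
   \tfrac r2<\|M\|\leqslant r,\qquad \tfrac s2<|Mv|\leqslant s
   \qquad\text{and}\qquad |Mv\wedge w|\leqslant\|M\|^{-3}.
\]
It can only occur when $1\leqslant r\leqslant2\ee^{\kappa t}$ and
$1/r\leqslant s\leqslant r$, so there are $O(t^2)$ relevant pairs
$(r,s)$. Let $X=\{av+bv^{\perp}\mid |a|\leqslant r,\ |b|\leqslant1/r\}$.
On our event, each $x\in X$ satisfies $|Mx|\leqslant rs+1\leqslant2rs$
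and $|Mx\wedge Mv|=|x\wedge v|\leqslant1/r$. The triangle inequality
for sines of angles now yields
\[
   |Mx\wedge w|\,\leqslant\,
   \frac{|Mx\wedge Mv|+|Mx|\,|Mv\wedge w|}{|Mv|}
   \,\leqslant\,\frac2{rs}+\frac{32}{r^2}\,\leqslant\,\frac{34}{rs}\,.
\]
So, $MX$ lies in the centred rectangle $Y$ with half-sides $2rs$ along
$w$ and $34/(rs)$ across. As $|Y|=68\,|X|$, the event has probability
at most $9\rho^m$ by \eqref{eq:incl}. Summation over $r$ and $s$
completes the proof.
\end{proof}

The first estimate only gives stretched exponential growth. Because the
second one is relative to the norm of $M_Q$, it allows us to improve
this to exponential growth.

\begin{theorem}\label{thm:positive}
If $\eta$ is stationary and ergodic with thin disorder, and
$\lambda\ne0$, then $\gamma(E)>0$ for every $E\in\RR$.
\end{theorem}

\begin{proof}
Outside $\cE$, this is clear from the Thouless formula. Fix $E\in\cE$
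and put $g(L)=\EE\log\|M_{[1,L]}\|$. This function is subadditive, with
$0\leqslant g(L)\leqslant\kappa L$. The first estimate of
Lemma~\ref{lem:matrix}, with $R=\rho^{-L^{\alpha}/2}$, shows that
\begin{equation}\label{eq:growth}
   g(L)\,\geqslant\,cL^{\alpha}\qquad\text{for all large }L .
\end{equation}

Let $L$ be large and $t=t_{3L}\leqslant L$. Cut $[1,2L+t]$ into
consecutive intervals $I_1$, $Q$ and $I_2$ of lengths $L$, $t$ and $L$.
Let $v$ be a unit vector along the major axis of the image of the unit
circle under $M_{I_1}$, and let $w$ be a unit vector that is most
contracted by $M_{I_2}$. Then
\[
   \|M_{I_2}M_QM_{I_1}\|\,\geqslant\,
   \|M_{I_1}\|\,\|M_{I_2}\|\,|M_Qv\wedge w| .
\]
The vectors $v$ and $w$ depend only on letters outside $Q$. By thin
disorder on $[1,3L]$ and Lemma~\ref{lem:matrix}, the quantity
\[
   \log\|M_{I_1}\|+\log\|M_{I_2}\|-3\log\|M_Q\|-\log\|M_{[1,2L+t]}\|
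\]
is positive with probability $o(1/L)$. It never exceeds $2\kappa L$, so
its expectation is at most $1$ for large $L$. Together with
$g(2L+t)\leqslant g(2L)+g(t)$, this gives the doubling inequality
\begin{equation}\label{eq:double}
   g(2L)\,\geqslant\,2g(L)-4g(t_{3L})-1 .
\end{equation}

Suppose that $\gamma(E)=0$. Then $2^{-i}g(2^iL)\to0$ as $i\to\infty$,
and \eqref{eq:double} telescopes to
\[
   g(L)\,\leqslant\,\sum_{i\geqslant0}2^{-i-1}
   \bigl(4g(t_{3\cdot2^iL})+1\bigr).
\]
Consequently, $g(L)=O(L^a)$ with $0<a\leqslant1$ implies
$g(L)=O(L^{a\beta})$. Starting from $a=1$, finitely many steps lead to
an exponent below $\alpha$, in contradiction to \eqref{eq:growth}.
\end{proof}

\section{Separation of eigenvalues and localisation}\label{sec:loc}

Put $\eps_L=\ee^{-6\kappa t_L}$. We begin with an estimate of Wegner
type.

\begin{lemma}\label{lem:wegner}
Let $L$ be large, let $\eta$ be distributed according to a rich
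template on $[1,L]$, and let $I\subseteq[1,L]$ be an interval with
$|I|\geqslant t_L$. For every $E\in\RR$, and conditionally on the
letters outside $I$, one has
\[
   \PP\bigl(\dist(E,\sigma(J_I))\leqslant\eps_L\bigr)
   \,\leqslant\,CL^3\rho^{L^{\alpha}} .
\]
\end{lemma}

\begin{proof}
Write $t=t_L$, $\eps=\eps_L$ and $I=[a,b]$. We may assume that
$\Delta=[E-\eps,E+\eps]$ lies in $\cE$, as the probability is $0$
otherwise. Fix $E'\in\Delta$ outside the finite set of all possible
eigenvalues of $J_I$, and put $G=(J_I-E')^{-1}$.

Given $x\in I$, choose an interval $Q=[p,q]\subseteq I$ of length $t$
that contains $x$. Let $u_\pm$ be the solutions at energy $E'$ with
$u_-(a-1)=0$ and $u_+(b+1)=0$, normalised so that
$v=(u_-(p),u_-(p-1))$ and $w=(u_+(q+1),u_+(q))$ are unit vectors. These
vectors depend only on the letters outside $Q$, and the Wronskian of
$u_-$ and $u_+$ is $M_Qv\wedge w$. Hence
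\[
   |G(x,x)|\,=\,\frac{|u_-(x)\,u_+(x)|}{|M_Qv\wedge w|}
   \,\leqslant\,\frac{\ee^{2\kappa t}}{|M_Qv\wedge w|}\,.
\]
By Lemma~\ref{lem:matrix}, this is at most $\ee^{5\kappa t}$ outside an
event of probability $Ct^2\rho^{L^{\alpha}}$. Summing over $x$, with
$K=L\ee^{5\kappa t}$, we get
\begin{equation}\label{eq:trace}
   \PP\bigl(|\tr(J_I-E')^{-1}|>K\bigr)\,\leqslant\,
   CL^3\rho^{L^{\alpha}} .
\end{equation}

Now suppose that $J_I$ has an eigenvalue in $\Delta$. As a function of
$E'\in\Delta$, the trace has at most $L$ poles, and its derivative is
at least $(2\eps)^{-2}$ elsewhere. The set of $E'\in\Delta$ where its
modulus is at most $K$ thus has measure at most $8(L+1)K\eps^2$, which
is less than $\eps$ for large $L$. So, the event in \eqref{eq:trace}
occurs for at least half of $\Delta$, and the claim follows from
Fubini's theorem.
\end{proof}

\begin{definition}
An interval of length $L$ is \emph{separated} for $\eta$ if any two
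disjoint subintervals $I_1$ and $I_2$ of length at least $t_L$ satisfy
$\dist(\sigma(J_{I_1}),\sigma(J_{I_2}))>\eps_L$.
\end{definition}

Let $\chi_L(n)$ be the indicator of the event that $[n,n+L-1]$ is not
separated, and let $p_L$ be its probability. Since $J_{I_1}$ depends
only on letters outside $I_2$, we can apply Lemma~\ref{lem:wegner} to
$I_2$ and to each eigenvalue of $J_{I_1}$. There are at most $L^4$
pairs of subintervals, so thin disorder gives
\begin{equation}\label{eq:pL}
   p_L\,\leqslant\,CL^8\rho^{L^{\alpha}}+\ee^{-L^{\alpha}}
\end{equation}
for large $L$. The next estimate is deterministic, and its right-hand
side does not depend on the position of $\Delta$.

\begin{lemma}\label{lem:count}
Let $L$ be large. For every interval $I=[a,b]$ and every real interval
$\Delta$ of length at most $\eps_L$, one has
\[
   n(I,\Delta)\,\leqslant\,7\Bigl(\frac{|I|}{L}+2\Bigr)
   +\sum_{a-L<n\leqslant b}\chi_L(n) .
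\]
\end{lemma}

\begin{proof}
Write $t=t_L$. First, an interval $I'$ with $|I'|<t$ has
$n(I',\Delta)\leqslant1$. Indeed, the eigenvalues of $J_{I'}$ are
simple. Let $u_1$ and $u_2$ be eigenfunctions for $E_1\ne E_2$, both
equal to $1$ at the left endpoint. Differentiating the transfer
matrices with respect to the energy gives
$\|u_1-u_2\|\leqslant t^{3/2}\ee^{\kappa t}|E_1-E_2|$, while
orthogonality gives $\|u_1-u_2\|\geqslant1$. So $|E_1-E_2|>\eps_L$.

Next, every subinterval $I'$ of a separated interval of length $L$ has
$n(I',\Delta)\leqslant5$. Otherwise, by Fact~\ref{fact:standard}(4), we
can cut $I'$ into $I_1$ and $I_2$ with $n(I_1,\Delta)=2$ and
$n(I_2,\Delta)\geqslant2$. By the first step, both parts have length at
least $t$. Their spectra both meet $\Delta$, which contradicts
separation.

Finally, partition $\ZZ$ into consecutive blocks of length $L$, at most
$|I|/L+2$ of which meet $I$. Each cut adds at most $2$ to the count, a
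separated block contributes at most $5$, and any other block at most
$L$. Averaging over the $L$ possible partitions gives the claim.
\end{proof}

We apply this along the scales $L=2^j$. Given $E$, let $\Delta_j$ be
the open interval of length $\eps_{2^j}$ centred at $E$. These
intervals are nested, and
\begin{equation}\label{eq:shell}
   \log\frac1{|E-x|}\,\leqslant\,C2^{\beta j}
   \qquad\text{for }x\in\Delta_j\setminus\Delta_{j+1}.
\end{equation}
For large $k$, we put
\[
   \delta_k=\bigl(\tfrac12\eps_{2^k}\bigr)^2
   \qquad\text{and}\qquad
   s_k=\sum_{j\geqslant k}2^{\beta j}\bigl(2^{-j}+p_{2^j}\bigr).
\]
Both tend to $0$, the latter by \eqref{eq:pL} and $\beta<1$.
Considering the cases $x\in\Delta_k$ and $x\notin\Delta_k$ in turn, one
finds for real $x\ne E$ that
\begin{equation}\label{eq:log}
   0\,\leqslant\,\log|E+\ii\delta_k-x|-\log|E-x|\,\leqslant\,
   \delta_k+1_{\Delta_k}(x)\log\frac1{|E-x|}\,.
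\end{equation}

\begin{coro}\label{coro:cont}
The functions $\gamma_k(E)=\int\log|E+\ii\delta_k-x|\dd\nu(x)$ satisfy
\[
   0\,\leqslant\,\gamma_k-\gamma\,\leqslant\,\delta_k+Cs_k .
\]
In particular, $\gamma$ is continuous on $\RR$, and
$\gamma_*:=\min_{\cE}\gamma$ is positive.
\end{coro}

\begin{proof}
Apply Lemma~\ref{lem:count} to $I=[1,N]$, divide by $N$ and let
$N\to\infty$. Fact~\ref{fact:trace} and the ergodic theorem give
$\nu(\Delta_j)\leqslant7\cdot2^{-j}+p_{2^j}$, so $\nu$ has no atoms.
Now integrate \eqref{eq:log}, using \eqref{eq:shell} and the Thouless
formula. Positivity is Theorem~\ref{thm:positive}.
\end{proof}

Let $j(N)$ be the least $j$ with $2^{j-1}>N$. We call an interval $I$
\emph{non-resonant} for $E$ and $N$ if $J_I$ has no eigenvalue in
$\Delta_{j(N)}$.

\begin{prop}\label{prop:det}
The following estimates hold as $N\to\infty$, uniformly in $E\in\cE$
and in the intervals $I\subseteq[-N,N]$.
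\begin{itemize}
\item[(1)] For every generic sequence,
  $\log|P_I(E)|\leqslant|I|\,\gamma(E)+o(N)$.
\item[(2)] Almost surely, $\log|P_I(E)|\geqslant|I|\,\gamma(E)-o(N)$
  whenever $I$ is non-resonant for $E$ and $N$.
\end{itemize}
\end{prop}

\begin{proof}
Fix a large $k$. By Fact~\ref{fact:trace}, we have
\begin{equation}\label{eq:complex}
   \log|P_I(E+\ii\delta_k)|\,=\,|I|\,\gamma_k(E)+o(N)
\end{equation}
with the required uniformity. Since
$|P_I(E)|\leqslant|P_I(E+\ii\delta_k)|$ and $k$ is arbitrary, claim (1)
follows from Corollary~\ref{coro:cont}.

For (2), consider $\Psi_k(n)=\sum_{j\geqslant k}2^{\beta j}
\chi_{2^j}(n)$. This is a stationary ergodic sequence with mean at most
$s_k$, and it does not depend on $E$. Let $I$ be non-resonant. We sum
\eqref{eq:log} over the eigenvalues of $J_I$, and use \eqref{eq:shell}
and Lemma~\ref{lem:count}, to obtain
\[
\begin{split}
   \log\Bigl|\frac{P_I(E+\ii\delta_k)}{P_I(E)}\Bigr|
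   \,&\leqslant\,\delta_k|I|
      +C\sum_{k\leqslant j<j(N)}2^{\beta j}\,n(I,\Delta_j)\\
   &\leqslant\,CN(\delta_k+s_k)+CN^{\beta}
      +C\sum_{|n|\leqslant3N}\Psi_k(n).
\end{split}
\]
By the ergodic theorem, the last line is almost surely at most
$CN(\delta_k+s_k)+o(N)$, for all large $k$ at once. Combining this with
\eqref{eq:complex} and $\gamma_k\geqslant\gamma$, and letting
$k\to\infty$, we obtain (2).
\end{proof}

\begin{theorem}\label{thm:loc}
Let $\eta$ be stationary and ergodic with thin disorder, and let
$\lambda\ne0$. Then the following statements hold almost surely.
\begin{itemize}
\item[(1)] The operator $J$ has pure point spectrum, and every
  eigenfunction $\psi$, with eigenvalue $E$, satisfies
  \[
     \limsup_{|y|\to\infty}\frac{\log|\psi(y)|}{|y|}
     \,\leqslant\,-\gamma(E)\,<\,0 .
  \]
\item[(2)] For each $x\in\ZZ$, there is a constant $C_{\eta,x}$ such
  that, for all $y\in\ZZ$,
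  \[
     \sup_{s\in\RR}\,
     \bigl|\langle\delta_y,\ee^{-\ii sJ}\delta_x\rangle\bigr|
     \,\leqslant\,C_{\eta,x}\,\ee^{-\gamma_*|y|/3}.
  \]
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq:pL} and the Borel--Cantelli lemma, the intervals
$[-2^{j-1},2^{j-1}-1]$ are almost surely separated for all large $j$.
Fix a sequence with this property for which
Proposition~\ref{prop:det} holds.

Let $x\in\ZZ$ and $a,b>0$ with $a+b<1$ be given. For large $|y|$, let
$I_x$ and $I_y$ be the intervals with centres $x$ and $y$, and with
radii $r_x=\lfloor a|y|\rfloor$ and $r_y=\lfloor b|y|\rfloor$. With
$N=2|y|$, they are disjoint subintervals of $[-N,N]$, each longer than
$t_{2^{j(N)}}$. By separation, for \emph{every} $E\in\cE$, at least one
of them is non-resonant for $E$ and $N$. Let $z\in\{x,y\}$ be its
centre. Fact~\ref{fact:standard}(3) and Proposition~\ref{prop:det} show
that every solution of $J\psi=E\psi$ satisfies
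\begin{equation}\label{eq:decay}
   |\psi(z)|\,\leqslant\,\ee^{-r_z\gamma(E)+o(|y|)}
   \bigl(|\psi(z-r_z-1)|+|\psi(z+r_z+1)|\bigr),
\end{equation}
where the error term is uniform in $E$.

Let $\psi\ne0$ be polynomially bounded, and choose $x$ with
$\psi(x)\ne0$. Since $\gamma(E)>0$, the case $z=x$ of \eqref{eq:decay}
is impossible for large $|y|$. So $z=y$, and
$|\psi(y)|\leqslant\ee^{-b\gamma(E)|y|+o(|y|)}$. Here, $b$ can be
arbitrarily close to $1$. Every energy in Fact~\ref{fact:standard}(2)
is thus an eigenvalue, and there are only countably many of these. This
proves (1).

For (2), take $a=b=\frac25$ and an orthonormal basis $(\psi_i)$ of
eigenfunctions. For each $i$, estimate one factor of
$|\psi_i(x)\psi_i(y)|$ by \eqref{eq:decay}. As
$\sum_i|\psi_i(n)|^2=1$ for every $n$, the Cauchy--Schwarz inequality
gives
\[
   \sum_i|\psi_i(x)\,\psi_i(y)|\,\leqslant\,
   4\,\ee^{-\frac25\gamma_*|y|+o(|y|)} .
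\]
The left-hand side bounds
$|\langle\delta_y,\ee^{-\ii sJ}\delta_x\rangle|$ for all $s$.
\end{proof}

For an individual sequence, Theorem~\ref{thm:positive} has the
following consequence, by an argument from \cite{Sim}.

\begin{coro}\label{coro:capacity}
For every generic sequence of a stationary ergodic process with thin
disorder, the spectral measures of $J$ are concentrated on a set of
logarithmic capacity zero, and hence of Hausdorff dimension zero.
\end{coro}

\begin{proof}
Let $\psi\ne0$ be a polynomially bounded solution at $E\in\cE$. Apply
Fact~\ref{fact:standard}(3) to $I=[-N,N]$ and a fixed $x$ with
$\psi(x)\ne0$. Proposition~\ref{prop:det}(1) then gives
\[
   \limsup_{N\to\infty}\frac{\log|P_{[-N,N]}(E)|}{2N+1}
   \,\leqslant\,\frac{\gamma(E)}2\,<\,\gamma(E).
\]
The normalised eigenvalue distributions of $J_{[-N,N]}$ converge weakly
to $\nu$ by Fact~\ref{fact:trace}. The upper envelope theorem
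\cite[App.~A]{Sim} states that the left-hand side therefore equals
$\int\log|E-x|\dd\nu(x)=\gamma(E)$ outside a set of capacity zero. Now
use Fact~\ref{fact:standard}(2).
\end{proof}

\section{Application to weak model sets}\label{sec:appl}

It remains to find thin disorder in weak model sets. To \emph{sieve} a
word by an integer $b$ means to replace its letters by $0$ on one
uniformly chosen residue class modulo $b$.

\begin{lemma}\label{lem:sieve}
Fix $a\in(0,1)$ and $c_0>0$, put $\alpha=a/3$ and $\beta=1-a/2$, and
let $L$ be large. Let $\eta'$ be a word on $[1,L]$ with at least
$c_0t_L$ occurrences of $11$ in each subinterval of length $t_L$. Sieve
it independently by the members of a finite set $\cB'$ of integers
$b>2L$ with
\[
   \tfrac14L^{a-1}\,\leqslant\,S:=\sum_{b\in\cB'}\frac1b
   \,\leqslant\,L^{a-1}.
\]
Then the law of the resulting word is within $\frac12\ee^{-L^{\alpha}}$
of a mixture of rich templates.
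\end{lemma}

\begin{proof}
Choose a maximal family of disjoint pairs $\{n,n+1\}$ on which $\eta'$
reads $11$, and call them \emph{slots}. For each $b\in\cB'$, attach
three classes modulo $b$ to each slot, namely those of its two sites
and one that misses $[1,L]$. Since $b>2L$, these triples can be chosen
pairwise disjoint. We say that $b$ \emph{selects} a slot if its random
class lies in the attached triple, and we call a slot \emph{free} if it
is selected by exactly one modulus.

Condition on the slot, if any, that each modulus selects, and on the
precise class of each modulus that does not select a free slot. The
classes of the other moduli are still independent and uniform in their
triples. So, the conditional law of the sieved word is a template whose
free pairs are the free slots.

Let $Q$ be a subinterval of length $t_L$. Every occurrence of $11$
meets a slot, and a slot meets at most three occurrences. The number
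$A$ of slots in $Q$ thus satisfies $ct_L\leqslant A\leqslant t_L$. The
number $Z$ of moduli that select one of them is a sum of independent
Bernoulli variables, with mean $\mu=3AS\geqslant cL^{a/2}$. By
Chernoff's bound, $\mu/2\leqslant Z\leqslant2\mu$ with probability at
least $1-2\ee^{-c\mu}$.

Given which moduli these are, their slots are independent and uniform
among the $A$ slots. When they are revealed one by one, each repeats an
earlier slot with conditional probability at most $Z/A\leqslant6S$. The
probability of more than $Z/4$ repetitions is therefore at most
$2^Z(6S)^{Z/4}\leqslant\ee^{-Z}$. If there are no more than that, $Q$
contains at least $Z/2\geqslant L^{\alpha}$ free slots. Summing over
$Q$, the templates that are not rich have total weight at most
$CL\exp(-cL^{a/2})\leqslant\frac12\ee^{-L^{\alpha}}$.
\end{proof}

Let $\cB$ be a set of pairwise coprime integers $b\geqslant2$ with
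$\sum_{b\in\cB}1/b<\infty$, and write
$\tau(x)=\sum_{b\in\cB,\,b>x}1/b$. Let $H_0$ be a compact metrisable
Abelian group, possibly trivial, and let $W_0\subseteq H_0$ be compact
with boundary of measure zero. We consider
\begin{equation}\label{eq:sieve}
   H=H_0\times\prod_{b\in\cB}\ZZ/b\ZZ
   \qquad\text{and}\qquad
   W=W_0\times\prod_{b\in\cB}\bigl(\ZZ/b\ZZ\setminus\{0\}\bigr),
\end{equation}
together with an element $e=(e_0,1,1,\ldots)$ that generates a dense
subgroup. The process \eqref{eq:wms} is then a regular model set,
sieved independently by all $b\in\cB$. For trivial $H_0$, we obtain the
one-dimensional coprime sublattice families of \cite{BHS}.

\begin{theorem}\label{thm:sieve}
In the setting of \eqref{eq:sieve}, assume that
\begin{itemize}
\item[(A)] $w:=\theta\bigl(W\cap(W-e)\bigr)>0$, and
\item[(B)] $\tau(x)\geqslant x^{a-1}$ for some $a\in(0,1)$ and all
  large $x$.
\end{itemize}
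Then $\eta_h$ has thin disorder. So, for every $\lambda\ne0$, the
Lyapunov exponent is continuous and positive on $\RR$, and both
conclusions of Theorem~$\ref{thm:loc}$ hold for almost every $h\in H$.
Moreover, $\eta_0$ is generic, so Corollary~$\ref{coro:capacity}$
applies to it.
\end{theorem}

\begin{proof}
Take $\alpha$ and $\beta$ as in Lemma~\ref{lem:sieve}, let $L$ be large
and write $t=t_L$. By (B), $\tau(2L)>\frac12L^{a-1}$, while each term
of this sum is less than $\frac12L^{a-1}$. We can thus choose
$\cB'\subset\cB$ as in Lemma~\ref{lem:sieve}. Let $\eta'$ be the word
obtained by sieving with $\cB\setminus\cB'$ only. It is independent of
the classes of the moduli in $\cB'$.

Fix $b_0$ with $\tau(b_0)\leqslant w/100$, and let $W'\supseteq W$ be
the window in which only the moduli $b\leqslant b_0$ impose a
condition. The set $W'\cap(W'-e)$ has measure at least $w$ and boundary
of measure zero. By unique ergodicity of the rotation, the word defined
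by $W'$ has at least $wt/2$ occurrences of $11$ in each interval $Q$ of
length $t$, for every $h$.

The moduli in $(b_0,t]$ delete at most $2t\,\tau(b_0)\leqslant wt/50$
sites of $Q$. The moduli $b>t$ meet $Q$ independently, in at most one
site each, and the expected total is $t\,\tau(t)\leqslant wt/100$. By
Chernoff's bound, they delete at most $wt/10$ sites with probability at
least $1-\ee^{-ct}$. Each deletion destroys at most two occurrences.
So, outside an event of probability
$L\ee^{-ct}\leqslant\frac12\ee^{-L^{\alpha}}$, the word $\eta'$ meets
the hypothesis of Lemma~\ref{lem:sieve} with $c_0=w/4$. This proves
thin disorder.

Finally, for any $b_0$, all words in the sequence $1_{W'}(ne)$ have the
frequencies prescribed by $W'$, as $W'$ has boundary of measure zero.
A modulus $b$ has at most $N/b$ multiples in $[1,N]$. Hence this
sequence differs from $\eta_0$ at no more than $N\tau(b_0)$ sites of
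$[1,N]$, and likewise of $[-N,-1]$. Since also
$\theta(W'\setminus W)\leqslant\tau(b_0)$, genericity follows by
letting $b_0\to\infty$.
\end{proof}

For $\cB=\{p^k\mid p\text{ prime}\}$ and trivial $H_0$, we have
$w=\prod_p(1-2p^{-k})>0$, and (B) holds for any $a<1/k$ by Chebyshev's
estimates. We thus obtain the following.

\begin{coro}\label{coro:kfree}
Let $k\geqslant2$ and $\lambda\ne0$. For almost every element of the
hull of the $k$-free integers, with respect to the patch frequency
measure, $J$ has pure point spectrum with exponentially decaying
eigenfunctions and is dynamically localised. For the set of $k$-free
integers itself, the spectral measures are concentrated on a set of
capacity zero. \qed
\end{coro}

\begin{remark}
Neither assumption in Theorem~\ref{thm:sieve} can simply be dropped. If
$2\in\cB$, then (A) fails, and at $E=0$ the transfer matrices over
suitably aligned pairs of sites are triangular with diagonal entries
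$-1$. Hence $\gamma(0)=0$.

Concerning (B), let $H_0$ be trivial, let $\cB=\{b_1<b_2<\cdots\}$ be
infinite and put $q_j=b_1\cdots b_j$. With probability at least
$1-3q_j\tau(b_j)$, the sequence is $q_j$-periodic on $(-q_j,2q_j]$. If
$\liminf_jq_j\tau(b_j)=0$, this happens almost surely for infinitely
many $j$, and Gordon's argument \cite{DP} excludes eigenvalues. By
\cite{Kot}, the spectrum is then purely singular continuous. Weak model
sets of maximal density thus realise both singular spectral types.
\exend
\end{remark}

\begin{remark}
Take $H_0=\TT=\RR/\ZZ$, an irrational $e_0\in(\frac12,1)$, an arc $W_0$
of length $e_0$, and $\cB=\{p^2\mid p>p_0\}$. Theorem~\ref{thm:sieve}
shows that a Sturmian chain is localised by a sieve of arbitrarily
small density, without any diffuse scattering being created. \exend
\end{remark}

The phenomenon does not require an arithmetic internal space. It
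already occurs within the Sturmian cut and project scheme.

\begin{theorem}\label{thm:circle}
Let $H=\TT$, let $e$ be irrational, and let $W_0$ be a closed arc with
$w:=\theta(W_0\cap(W_0-e))>0$. For every $\delta>0$, there is a compact
set $W\subseteq W_0$ with $\theta(W_0\setminus W)<\delta$ such that
$\eta_h$ has thin disorder. In particular, for every $\lambda\ne0$ and
almost every $h$, the weak model set $\eta_h$ has maximal density and
satisfies both conclusions of Theorem~$\ref{thm:loc}$.
\end{theorem}

\begin{proof}
Let $\cB=\{j^2\mid j\geqslant j_0\}$, with
$\sum_{b\in\cB}1/b<\min(\delta,w/100)$. Coprimality is not needed here.
Choose positive integers $k_b$ inductively such that $k_be$ is within
$\ee^{-b}$ of $1/b$ in $\TT$, and $k_b\geqslant\ee^bK_b$ with
$K_b=1+\sum_{b'<b}k_{b'}$. Put
\[
   Z_b=\{h\in\TT\mid k_bh\in(0,1/b)\bmod1\}
   \qquad\text{and}\qquad
   W=W_0\setminus\bigcup_{b\in\cB}Z_b .
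\]
Then $W$ is compact and $\theta(W_0\setminus W)<\delta$.

Fix a large $L$ and some $b>2L$ in $\cB$. Let $\xi$ be the word on
$[1,L]$ defined by $W_0\setminus\bigcup_{b'<b}Z_{b'}$. As a function of
$h$, it has at most $2LK_b$ discontinuities. On every interval
$[i/k_b,(i+1)/k_b]$ that contains none of them, $\xi$ is constant and
$k_bh$ is uniformly distributed. So, up to an error $2L\ee^{-b}$ in
total variation, $k_bh$ is independent of $\xi$.

The set $Z_b$ deletes the sites $n$ with $k_bh+nk_be\in(0,1/b)$.
Replacing $k_be$ by $1/b$ alters these sites within $[1,L]$ with
probability at most $4L^2\ee^{-b}$, and turns them into a uniformly
distributed class modulo $b$. Removing $Z_b$ is thus the same as
sieving by $b$, up to an error $6L^2\ee^{-b}$. The sum of these errors
over $b>2L$ is at most $\ee^{-L}$. We may therefore replace all $Z_b$
with $b>2L$ by independent sieves.

Now take $a=\frac13$, so that (B) holds and
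$t=t_L=\lceil L^{5/6}\rceil$, and choose $\cB'$ as before. In an
interval $Q$ of length $t$, the arc $W_0$ produces at least $wt/2$
occurrences of $11$. Since $k_be\in[\frac1{2b},\frac2b]$ modulo $1$,
the set $Z_b$ deletes at most $4t/b+4$ sites of $Q$. The sets with
$b\leqslant2L$ thus delete at most $wt/25+4\sqrt{2L}\leqslant wt/20$
sites. The independent sieves delete at most $wt/10$ sites, with
probability at least $1-\ee^{-ct}$. As
$\ee^{-L}+L\ee^{-ct}\leqslant\frac12\ee^{-L^{\alpha}}$, thin disorder
follows from Lemma~\ref{lem:sieve} with $c_0=w/5$.
\end{proof}

Let us return to the relation between the two kinds of spectra. The
spectral \emph{type} of the diffraction does not decide whether
electrons are localised. For the $k$-free integers, the actual
intensities do, because the phase problem has a unique solution.

\begin{prop}\label{prop:phase}
In \eqref{eq:sieve}, let $H_0$ be trivial and $\theta(W)>\frac12$. Any
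stationary ergodic process with values in $\{0,1\}$ that has the same
diffraction measure as $\eta_h$ has the same law as $\eta_h$. In
particular, every such process with the diffraction of the $k$-free
integers satisfies the conclusions of Theorem~$\ref{thm:loc}$.
\end{prop}

\begin{proof}
No Fourier coefficient of $1_W$ vanishes. The given process thus has
all $\chi(e)$ with $\chi\in\widehat H$ as eigenvalues, and its letter
at $0$ lies in the closed span of the corresponding eigenfunctions. By
the Halmos--von Neumann theorem, it has the form $1_A(h+ne)$ for some
measurable $A\subseteq H$, where $|\widehat{1_A}|=|\widehat{1_W}|$.

Fix $b\in\cB$ and write $H=\ZZ/b\ZZ\times H'$, with Haar measure
$\theta'$ on $H'$. Let $A_y\subseteq\ZZ/b\ZZ$ be the fibre of $A$ over
$y\in H'$, and let $Y$ be the set of $y$ with $0<|A_y|<b$. For a
non-trivial character $\chi$ of $\ZZ/b\ZZ$, the function
$F_\chi(y)=\frac1b\sum_{x\in A_y}\overline{\chi(x)}$ vanishes outside
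$Y$. With $u=\theta(W)\,b/(b-1)$, comparison with $W$ and Parseval's
identity give
\[
   \Bigl|\int F_\chi\dd\theta'\Bigr|=\frac ub
   \qquad\text{and}\qquad
   \int|F_\chi|^2\dd\theta'=\frac u{b^2}\,.
\]
The Cauchy--Schwarz inequality yields $\theta'(Y)\geqslant u$. On the
other hand, $\sum_{\chi\ne1}|F_\chi(y)|^2=|A_y|(b-|A_y|)/b^2$ is at
least $(b-1)/b^2$ on $Y$, whence $\theta'(Y)\leqslant u$. So, equality
holds in both steps. Each $F_\chi$ is then almost everywhere constant
on $Y$, which makes $A_y$ a fixed set, of size $1$ or $b-1$.

If the size were $1$, the complement of $A$ would have measure at least
$u(b-1)/b=\theta(W)$. This is impossible, since
$\theta(A)=\theta(W)>\frac12$. So, the fixed set omits a single class
$x_b$. The fibres over $Y$ already account for the entire measure of
$A$, so almost every point of $A$ has a $b$-coordinate different from
$x_b$. As this holds for every $b$, we get $A\subseteq W+(x_b)_b$ up to
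a null set, and the two sets have the same measure.
\end{proof}

Two natural questions remain open. We do not know whether the operator
of the square-free integers themselves, which form a single point of
the hull, has pure point spectrum. Also, our arguments use transfer
matrices, and do not apply to the visible lattice points in dimension
$d\geqslant2$.

\end{document}
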